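\documentclass[10pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\bar{\overline}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\first}{\operatorname{first}}
\newcommand{\last}{\operatorname{last}}
\newcommand{\FN}{F_N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn-rem}[thm]{Definition-Remark}
\newtheorem{convention}[thm]{Convention}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

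\title[Prescribed forward and backward stretch factors]
{Stationary graph towers with prescribed forward and backward stretch factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A fully irreducible automorphism $\phi$ of a free group $\FN$ gives rise to two stationary graph towers, one for $\phi$ and one for $\phi^{-1}$. Their invariant measures are rescaled by the stretch factors $\lambda(\phi)$ and $\lambda(\phi^{-1})$. We show that any two Perron numbers $\alpha,\beta>1$ occur as $\lambda(\phi)$ and $\lambda(\phi^{-1})$ for some atoroidal fully irreducible $\phi$, in every sufficiently large rank.

As a consequence, any two weak Perron numbers greater than $1$ are the expansion factors of a train track automorphism and of its inverse. This settles a problem raised by W.~Thurston.
\end{abstract}

\subjclass[2020]{Primary 20F65, 20E36, Secondary 37B10, 11R06}
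\keywords{Train track maps, stretch factors, Perron numbers, currents on free groups, graph towers}

\maketitle

\section{Introduction}
\label{introduction}

The objects studied in this paper are the {\em stationary graph towers}
\begin{equation}
\label{tower}
\ldots \overset{f}{\longrightarrow} \Gamma \overset{f}{\longrightarrow} \Gamma \overset{f}{\longrightarrow} \Gamma
\end{equation}
given by a train track map $f$ which represents an automorphism $\phi$ of the free group $\FN$. B\'edaride, Hilion and Lustig \cite{BHL} have described the invariant measures on the lamination of such a tower through the non-negative eigenvectors of the transition matrix $M(f)$. If $\phi$ is fully irreducible, there is up to scale only one such measure. Viewed as a current on $\FN$, it is multiplied under $\phi$ by the Perron--Frobenius eigenvalue of $M(f)$, the {\em stretch factor} $\lambda(\phi)$.

An automorphism has a second tower, which belongs to $\phi^{-1}$. Both are needed as soon as one studies a tree in the boundary of Outer space together with its dual currents: the attracting tree of $\phi$ is governed by the first tower, and the current dual to it by the second. For a pseudo-Anosov homeomorphism the two towers have the same stretch factor. For free groups they need not, and it has been unclear how much the first tower knows about the second.

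For the stretch factors we give a complete answer. Recall that a real algebraic integer $\alpha\geq 1$ is a {\em Perron number} if all its other Galois conjugates have modulus less than $\alpha$, and a {\em weak Perron number} if they have modulus at most $\alpha$. The stretch factor of a fully irreducible automorphism is a Perron number greater than $1$. Once the rank is allowed to be large, there is no other restriction:

\begin{thm}
\label{main}
Let $\alpha>1$ and $\beta>1$ be any two Perron numbers. Then for every sufficiently large $N$ there exists an atoroidal fully irreducible $\phi\in\Out(\FN)$ with
$$\lambda(\phi)=\alpha \qquad\text{and}\qquad \lambda(\phi^{-1})=\beta\,.$$
\end{thm}

For an arbitrary automorphism, $\lambda(\phi)$ denotes the maximal exponential growth rate of a conjugacy class. We obtain the full list of possible pairs:

\begin{cor}
\label{weak}
A pair $(\alpha,\beta)$ of real numbers equals $(\lambda(\phi),\lambda(\phi^{-1}))$ for some automorphism $\phi$ of a finitely generated free group if and only if either $\alpha=\beta=1$, or $\alpha$ and $\beta$ are weak Perron numbers greater than $1$. In the second case $\phi$ can be chosen so that both $\phi$ and $\phi^{-1}$ are represented by train track maps with irreducible transition matrices.
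\end{cor}

\subsection*{Thurston's problem}
Thurston \cite{Th} proved that every weak Perron number is the expansion factor of a train track representative of some free group automorphism; a detailed account is given in \cite{DDH}. His construction does not prescribe the expansion factor of the inverse. He also determined the pairs $(\lambda(\phi),\lambda(\phi^{-1}))$ for {\em bipositive} automorphisms, where $\phi$ is positive and $\phi^{-1}$ becomes positive after some generators are inverted. For those, $\alpha$ and $\beta$ are algebraic units, and all conjugates of $\alpha$ and of $\beta^{-1}$ lie in the annulus $\beta^{-1}\leq |z|\leq\alpha$. He left the general case open, and pointed to the possibility that every pair of weak Perron numbers greater than $1$ occurs. Corollary \ref{weak} confirms this. We do not know of an earlier proof of the one-sided part of Theorem \ref{main} either, namely that every Perron number greater than $1$ is the stretch factor of a {\em fully irreducible} automorphism.

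\subsection*{The role of the rank}
Handel and Mosher \cite{HM1} proved that $\log\lambda(\phi)/\log\lambda(\phi^{-1})$ is bounded in terms of $N$; see also \cite{AB}. Hence the threshold for $N$ in Theorem \ref{main} must depend on $\alpha$ and $\beta$. They also showed $\lambda(\phi)>\lambda(\phi^{-1})$ for parageometric $\phi$ \cite{HM2}. Theorem \ref{main} says that no inequality or arithmetic relation between the two stretch factors holds for all fully irreducible automorphisms of all ranks.

\subsection*{Trees and their dual currents}
The passage from a tree to the tower which carries its dual currents has been studied in \cite{CH,NPR}. In \cite{BGT} trees and dual currents are constructed together, from a sequence of automorphisms and from their inverses. In the stationary case our result shows that the scaling factor of a tree and that of its dual current can be chosen independently of each other, see Corollary \ref{currents}.

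\subsection*{The construction}
We use a bi-infinite family of generators $x_{n,\tau}$, where $n\in\Z$ and $\tau$ runs through a finite set. They are subject to the relations
\begin{equation}
\label{relation-intro}
P^{-1}\,x_{M,\tau}\,P \;=\; A\,\big(Q^{-1}\,x_{0,\tau}\,Q\big)\,B
\end{equation}
and to their shifts in $n$. The words $P,A,Q,B$ depend on $\tau$ and involve only indices strictly between $0$ and $M$. The resulting group is free, and $\phi$ is the shift. Relation (\ref{relation-intro}) has the same form when read forwards and backwards, so that we get explicit train track maps for both $\phi$ and $\phi^{-1}$. In each of them every generator is a loop at the end of a stick.

Prescribing the two stretch factors now amounts to solving two systems of equations, in $\Z[\alpha]$ and in $\Z[\beta]$, with the same non-negative integer unknowns. The obstacle is that $x_{0,\tau}$ and $x_{M,\tau}$ occur only once in (\ref{relation-intro}), which by itself would force $\alpha$ and $\beta$ to be units. We remove it by putting a single square into $A$. In a square the two inner copies of the stick cancel. The length of that stick was determined much earlier in the recursion, and it can be tuned to offset the contribution of $x_{0,\tau}$ in one direction and of $x_{M,\tau}$ in the other.

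\medskip
{\it Several ingredients are classical. Presentations of this shape are familiar from Magnus rewriting in one-relator groups, compare \cite{Br}. The use of a rational cone around the dominant eigendirection of a Perron number is due to Lind \cite{Li} and is also central in \cite{Th}. The lattice point argument in the appendix can be found in \cite{Kh}.}

\medskip
\noindent
{\em Organization of the paper:}
Section \ref{set-up} fixes the terminology and states the results that we quote. In \S\ref{ladders} we construct the two train track maps from relations of the form (\ref{relation-intro}). In \S\ref{equations} we solve the length equations, and in \S\ref{periodic} we exclude periodic conjugacy classes. The proofs are completed in \S\ref{applications}. The appendix contains the lemma on Perron numbers which is used in \S\ref{equations}.

\section{The set-up}
\label{set-up}

\subsection{Train track maps}

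Let $\Gamma$ be a finite connected graph, and let $f:\Gamma\to\Gamma$ map vertices to vertices and edges to non-trivial edge paths. The {\em transition matrix} $M(f)$ records how often $f(e')$ crosses $e$, in either direction. A {\em direction} at a vertex is an oriented edge which starts there, and $Df$ sends a direction $e$ to the first edge of $f(e)$. A {\em turn} is an unordered pair of directions at the same vertex. It is {\em non-degenerate} if the two directions are distinct.

The map $f$ is a {\em train track map} if $f^t(e)$ is reduced for every edge $e$ and every $t\geq1$. In this case the {\em Whitehead graph} at a vertex has the directions at this vertex as its vertices. Two of them are joined if some path $f^t(e)$ takes the turn which they form.

For an automorphism $\phi$ of $\FN$ we set
$$\lambda(\phi)=\sup_{g\neq1}\ \limsup_{t\to\infty}\ |\phi^t(g)|^{1/t},$$
where $|\cdot|$ is the cyclically reduced length in some basis. One calls $\phi$ {\em atoroidal} if no positive power of $\phi$ fixes a non-trivial conjugacy class. It is {\em fully irreducible} if no positive power fixes the conjugacy class of a non-trivial proper free factor.

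\begin{fact}[\cite{BH,BFH}]
\label{growth}
The number $\lambda(\phi)$ is a weak Perron number, and $\lambda(\phi)=1$ holds if and only if $\lambda(\phi^{-1})=1$. If $\phi$ is represented by a train track map $f$ with irreducible $M(f)$, then $\lambda(\phi)$ is the Perron--Frobenius eigenvalue of $M(f)$.
\end{fact}

\begin{prop}[\cite{Ka}]
\label{criterion}
Let $\phi\in\Out(\FN)$ be atoroidal. If $\phi$ is represented by a train track map with primitive transition matrix and with connected Whitehead graphs at all vertices, then $\phi$ is fully irreducible.
\end{prop}

\subsection{Words and small cancellation}

\begin{convention}
A non-empty reduced word is written as a product $W=z_1^{e_1}\cdots z_r^{e_r}$ of {\em syllables}. Here the $z_i$ are letters of the alphabet, $z_i\neq z_{i+1}$, and $e_i\in\Z\smallsetminus\{0\}$. We put $\first(W)=z_1$ and $\last(W)=z_r$. We say that $W$ {\em contains} the letters $z_1,\ldots,z_r$, regardless of the exponents.
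\end{convention}

A {\em piece} of a presentation is a word which occurs in two different ways as a subword of the cyclic relators and their inverses. The presentation satisfies $C'(1/6)$ if every piece in a relator $r$ is shorter than $|r|/6$. For such a presentation, a reduced annular diagram whose boundary words contain no more than half of any relator has at most two layers of regions \cite[Chapter V, Lemma 5.2, Theorems 5.3 and 5.5]{LS}. We use this in the following form.

\begin{prop}[\cite{LS}]
\label{annular}
Let $U$ and $U'$ be cyclically reduced words which represent conjugate non-trivial elements of a group with a $C'(1/6)$ presentation. Assume that no cyclic permutation of $U$ or $U'$ contains more than half of a relator, and that $U$ and $U'$ have no letter in common. Then there are relators $r$ and $r'$, possibly equal, such that each of the pairs $(U,r)$, $(r,r')$ and $(r',U')$ has a letter in common.
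\end{prop}

\section{Shift systems and ladders}
\label{ladders}

Throughout this section $\T$ is a finite set of {\em types}, and for every $\tau\in\T$ an integer $M_\tau\geq2$ is given. The letter $x_{n,\tau}$ is said to have {\em level} $n$ and type $\tau$. We consider the free group $F(\A)$ on
$$\A=\{x_{n,\tau}\mid \tau\in\T,\ 0\leq n<M_\tau\},$$
and we assume that its rank $N=\sum M_\tau$ is at least $3$. A {\em colouring} is a map $c:\T\to\{1,2,3\}$. The colour of a letter or of a syllable is that of its type.

\subsection{One train track map}

\begin{defn}
\label{shift-system}
A {\em shift system} consists of non-empty reduced words $P_\tau$ and $Y_\tau$ in $\A$, for $\tau\in\T$, such that the endomorphism $\phi$ of $F(\A)$ given by
$$\phi(x_{n,\tau})=x_{n+1,\tau}\quad(n<M_\tau-1),\qquad \phi(x_{M_\tau-1,\tau})=P_\tau Y_\tau P_\tau^{-1}$$
is an automorphism.
\end{defn}

We realize $F(\A)$ as the fundamental group of the following graph $\Gamma$. It has a central vertex $o$. For each $z\in\A$ it has a vertex $o_z$, a {\em stick} $s_z$ from $o$ to $o_z$, and a {\em loop} $\ell_z$ at $o_z$. A word $W=z_1^{e_1}\cdots z_r^{e_r}$ is represented by the reduced path
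$$[W]=s_{z_1}\ell_{z_1}^{e_1}\bar s_{z_1}\ \cdots\ s_{z_r}\ell_{z_r}^{e_r}\bar s_{z_r}\,.$$
Define $f:\Gamma\to\Gamma$ as follows. It fixes $o$. For $n<M_\tau-1$ it maps the stick and the loop of $x_{n,\tau}$ to those of $x_{n+1,\tau}$. For $z=x_{M_\tau-1,\tau}$ we set
$$f(o_z)=o,\qquad f(s_z)=[P_\tau],\qquad f(\ell_z)=[Y_\tau]\,.$$
Then $f$ induces $\phi$ on $\pi_1(\Gamma,o)$.

\begin{prop}
\label{one-sided}
Let a shift system, a colouring $c$ and a number $\alpha>1$ be given. Assume the following for every $\tau\in\T$.
\begin{enumerate}
\item[(T1)] Consecutive syllables of $P_\tau$, and of $Y_\tau$, have different colours.
\item[(T2)] The letter $\first(P_\tau)$ has colour $c(\tau)$.
\item[(T3)] The letters $\last(P_\tau)$, $\first(Y_\tau)$ and $\last(Y_\tau)$ have three different colours.
\item[(T4)] The word $Y_\tau$ contains $x_{0,\tau}$. For every type $\sigma$ it also contains $x_{n_\sigma,\sigma}$ and $x_{n_\sigma+1,\sigma}$, where $n_\sigma$ does not depend on $\tau$.
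\end{enumerate}
Assume furthermore:
\begin{enumerate}
\item[(T5)] There are numbers $p_\tau,y_\tau>0$ with the following property. If the stick and the loop of $x_{n,\tau}$ are given the lengths $\alpha^np_\tau$ and $\alpha^ny_\tau$, then $[P_\tau]$ has length $\alpha^{M_\tau}p_\tau$ and $[Y_\tau]$ has length $\alpha^{M_\tau}y_\tau$.
\end{enumerate}
Then $f$ is a train track map, $M(f)$ is primitive with Perron--Frobenius eigenvalue $\alpha$, and all Whitehead graphs of $f$ are connected.
\end{prop}

\begin{proof}
Call a turn {\em admissible} if it is a non-degenerate turn at some $o_z$, or if it is a turn at $o$ between the sticks of two letters of different colours. By (T1) the image of every edge takes only admissible turns.

The map $Df$ preserves the colours of the directions at $o$, by (T2). If $z=x_{n,\tau}$ with $n<M_\tau-1$, it sends the three directions at $o_z$ bijectively to those at the next such vertex. If $n=M_\tau-1$, it sends them to the sticks of $\last(P_\tau)$, $\first(Y_\tau)$ and $\last(Y_\tau)$, whose colours are distinct by (T3). Hence $Df$ maps admissible turns to admissible turns. By induction every path $f^t(e)$ takes only admissible turns, and so it is reduced.

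Write $e\to e'$ if $f(e)$ crosses $e'$, and let $\ell_\tau$ be the loop of $x_{M_\tau-1,\tau}$. Every edge leads along such arrows to a loop, and hence to some $\ell_\tau$. By (T4) every $\ell_\tau$ leads to every $\ell_\sigma$. It also leads to the stick and the loop of $x_{0,\tau}$, and from there to all edges of type $\tau$. Thus $M(f)$ is irreducible. By (T4) again, there are closed paths of arrows through $\ell_\tau$ of lengths $M_\tau-n_\tau$ and $M_\tau-n_\tau-1$. So $M(f)$ is primitive. By (T5) the map $f$ multiplies the length of every edge by $\alpha$. The lengths therefore form a positive left eigenvector of $M(f)$, and $\alpha$ is the Perron--Frobenius eigenvalue.

For $z=x_{n,\tau}$ the path $f^{n+1}(\ell_\tau)$ contains a subpath $s_z\ell_z^{e}\bar s_z$ with $e\neq0$, since $Y_\tau$ contains $x_{0,\tau}$. Hence the Whitehead graph at $o_z$ is connected.

At $o$, the sticks of the letters of a given $Y_\tau$ lie in one component of the Whitehead graph. By (T4) this component $C$ is the same for all $\tau$. The map $Df$ sends edges of the Whitehead graph at $o$ to edges of this graph, so that $Df(C)$ is connected. It meets $C$, because the stick of $x_{n_\sigma,\sigma}$ is mapped to that of $x_{n_\sigma+1,\sigma}$. Thus $Df(C)\subseteq C$. As $C$ contains the sticks of all $x_{0,\tau}$, it contains all sticks.
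\end{proof}

\subsection{Two train track maps}

\begin{defn-rem}
\label{ladder}
A {\em ladder} consists of non-empty reduced words $P_\tau,A_\tau,Q_\tau,B_\tau$, for $\tau\in\T$, in the letters $x_{n,\sigma}$ with $1\leq n<M_\sigma$. It defines the group $G$ with generators $x_{n,\tau}$, for all $n\in\Z$ and $\tau\in\T$, and with the relations
\begin{equation}
\label{forward}
x_{M_\tau,\tau}=P_\tau\,\big(A_\tau\,Q_\tau^{-1}\,x_{0,\tau}\,Q_\tau\,B_\tau\big)\,P_\tau^{-1}
\end{equation}
together with all relations obtained from these by adding the same integer to every level. Relation (\ref{forward}) is equivalent to
\begin{equation}
\label{backward}
x_{0,\tau}=Q_\tau\,\big(A_\tau^{-1}\,P_\tau^{-1}\,x_{M_\tau,\tau}\,P_\tau\,B_\tau^{-1}\big)\,Q_\tau^{-1}\,.
\end{equation}
The non-negative shifts of (\ref{forward}) successively express the generators with $n\geq M_\tau$ in terms of $\A$. The negative shifts of (\ref{backward}) do the same for the generators with $n<0$. Each relation is used exactly once, so that $G=F(\A)$.

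The shift $\phi:x_{n,\tau}\mapsto x_{n+1,\tau}$ is an automorphism of $G$. By (\ref{forward}) it is given by a shift system on the basis $\A$. By (\ref{backward}) its inverse is given by a shift system on the basis $\phi(\A)$, whose elements we relabel as $x'_{n,\tau}=x_{M_\tau-n,\tau}$ for $0\leq n<M_\tau$.
\end{defn-rem}

Assume now that every type $\tau$ carries two colours $c^+(\tau),c^-(\tau)$ and two positive numbers $v_\tau,w_\tau$, and that $\alpha,\beta>1$ are given. We put
$$\|x_{n,\tau}\|_+=\alpha^nv_\tau\qquad\text{and}\qquad\|x_{n,\tau}\|_-=\beta^{-n}w_\tau,$$
and for a word we set $\|z_1^{e_1}\cdots z_r^{e_r}\|_\pm=\sum|e_i|\,\|z_i\|_\pm$.

\begin{defn}
\label{balanced}
A ladder is {\em balanced} for $(\alpha,\beta)$ if the conditions below hold for every $\tau$. We omit the index $\tau$ from $M,P,A,Q,B,v,w$.
\begin{enumerate}
\item[(L1)] In each of $P,A,Q,B$, consecutive syllables differ in both colourings.
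\item[(L2)] $c^+(\first P)=c^+(\tau)\neq c^+(\first Q)$ and $c^-(\first Q)=c^-(\tau)\neq c^-(\first P)$.
\item[(L3)] Each of the triples $(\last P,\first A,\last B)$ and $(\last Q,\last A,\first B)$ has three different colours, in both colourings.
\item[(L4)] The word $A$ contains $x_{n_0,\sigma}$ and $x_{n_0+1,\sigma}$ for all $\sigma$, where $n_0$ does not depend on $\tau$.
\item[(L5)] All syllables of $P,A,Q,B$ have exponent $\pm1$, except for one syllable $x_{u,\tau}^2$ of $A$.
\item[(L6)] The numbers $p=\alpha^{-M}\|P\|_+$ and $q=\|Q\|_-$ satisfy $2p<v$ and $2q<w$, and
\begin{align}
\alpha^Mv&=v+2\|P\|_++2\|Q\|_++\|A\|_++\|B\|_+-2\alpha^{u}p\,,\label{E+}\\
w&=\beta^{-M}w+2\|P\|_-+2\|Q\|_-+\|A\|_-+\|B\|_--2\beta^{-u}q\,.\label{E-}
\end{align}
\end{enumerate}
\end{defn}

\begin{prop}
\label{two-sided}
Let $\phi$ be the shift of a ladder which is balanced for $(\alpha,\beta)$. Then $\phi$ and $\phi^{-1}$ are induced by base point preserving train track maps with primitive transition matrices and connected Whitehead graphs. Moreover $\lambda(\phi)=\alpha$ and $\lambda(\phi^{-1})=\beta$.
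\end{prop}

\begin{proof}
We apply Proposition \ref{one-sided} twice, and conclude by Fact \ref{growth}.

For $\phi$ we use the colouring $c^+$, the word $P$, and $Y=AQ^{-1}x_{0,\tau}QB$. At the junctions of the five factors of $Y$ we meet the pairs $(\last A,\last Q)$, $(\first Q,x_{0,\tau})$ twice, and $(\last Q,\first B)$. Thus (T1)--(T4) follow from (L1)--(L4).

For (T5) take $p_\tau=p$ and $y_\tau=v-2p>0$. Then the path of a syllable $x_{n,\sigma}^{\pm1}$ has length $\alpha^nv_\sigma$, while the path of $x_{u,\tau}^2$ has length $\alpha^u(2v-2p)$. Hence $[P]$ has length $\|P\|_+=\alpha^Mp$. The path $[Y]$ has length $\|Y\|_+-2\alpha^up$, and by (\ref{E+}) this equals $\alpha^Mv-2\|P\|_+=\alpha^My_\tau$.

For $\phi^{-1}$ we use the basis $x'_{n,\tau}$, the colouring $c^-$, the word $Q$, and $Y'=A^{-1}P^{-1}x_{M,\tau}PB^{-1}$. The pairs at the junctions are $(\first A,\last P)$, $(\first P,x_{M,\tau})$ twice, and $(\last P,\last B)$. Furthermore $\first Y'=\last A$ and $\last Y'=\first B$. So (T1)--(T4) follow again from (L1)--(L4).

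We give the stick and the loop of $x_{n,\tau}=x'_{M-n,\tau}$ the lengths $\beta^{-n}q$ and $\beta^{-n}(w-2q)$. These have the form required in (T5), with the constants $\beta^{-M}q$ and $\beta^{-M}(w-2q)$. Now $[Q]$ has length $q$, and by (\ref{E-}) the path $[Y']$ has length $\|Y'\|_--2\beta^{-u}q=w-2q$. This is (T5) for $\beta$.
\end{proof}

\begin{rem}
\label{signs}
Definition \ref{balanced} does not depend on the signs of the exponents in the words $B_\tau$. These signs will be chosen in \S\ref{periodic}.
\end{rem}

\section{Solving the length equations}
\label{equations}

From now on $\alpha,\beta>1$ are Perron numbers. The goal of this section is:

\begin{prop}
\label{existence}
There is a finite set $\T$ of types with the following property. For every sufficiently large $M_*$ and every choice of integers $M_\tau\in\{M_*,M_*+1\}$ there is a ladder which is balanced for $(\alpha,\beta)$. Its word lengths satisfy
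$$|P_\tau|+|A_\tau|+|Q_\tau|\leq CM_*\qquad\text{and}\qquad \theta^{M_*}\leq|B_\tau|\leq C^{M_*},$$
with constants $C,\theta>1$ that do not depend on $M_*$.
\end{prop}

\subsection{Blocks}

Put $\Lambda=\Z[\alpha]$ and $V=\Lambda\otimes_\Z\R$. We write $\vec x\in V$ for the vector given by $x\in\Lambda$, in order to distinguish it from the real number $x$. Multiplication by $\alpha\in\Lambda$ defines an endomorphism of $V$ whose eigenvalues are the Galois conjugates of $\alpha$, each of them simple. Let $\pi:V\to\R$ be the linear form with $\pi(\vec x)=x$, and let $\vec e$ be the eigenvector for the eigenvalue $\alpha$ with $\pi(\vec e)=1$. Fix a norm on $V$. Since $\alpha$ is a Perron number, there is a constant $C_0$ such that for all $x\in\Lambda$ and $m\geq0$
\begin{equation}
\label{perron}
\big\|\overrightarrow{\alpha^mx}\big\|\leq C_0\,\alpha^m\|\vec x\|\qquad\text{and}\qquad
\lim_{m\to\infty}\alpha^{-m}\,\overrightarrow{\alpha^mx}=x\,\vec e\,.
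\end{equation}
In the same way we define $\Lambda'=\Z[\beta]$, $V'$, $\pi'$ and $\vec e\,'$. In $V\times V'$, with the sum of the two norms, we consider the segment
$$J=\{(t\vec e,\vec e\,')\mid(\alpha\beta)^{-1}\leq t\leq\alpha\beta\}\,.$$

For a finite set $S\subseteq\Lambda\times\Lambda'$, a {\em block} $D$ is a finite family of elements of $S$ in which every element of $S$ occurs at least nine times. We write $(v(D),w(D))\in\Lambda\times\Lambda'$ for the sum of its members. The following lemma is proved in the appendix.

\begin{lem}
\label{blocks}
There are a finite set $S\subseteq\Lambda\times\Lambda'$ of pairs of positive real numbers, and constants $\epsilon,\rho_0>0$, such that the following holds.
\begin{enumerate}
\item Let $(\xi,\zeta)\in\Lambda\times\Lambda'$ and $\rho\geq\rho_0$, and assume that $\rho^{-1}(\vec\xi,\vec\zeta)$ is within distance $\epsilon$ of $J$. Then $\rho/2\leq\zeta\leq2\rho$, and there is a block $D$ with $v(D)=\xi$ and $w(D)=\zeta$.
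\item Let $\xi_m\in\Lambda$ and $\rho_m\to\infty$, with $\rho_m^{-1}\vec\xi_m\to\vec e$. Then for all large $m$ there is a block $D$ with $v(D)=\xi_m$. The same is true with $\Lambda'$, $\vec e\,'$ and $w(D)$ in place of $\Lambda$, $\vec e$ and $v(D)$.
\end{enumerate}
\end{lem}

We fix such a set $S$ and define the set of types as
$$\T=S\times\{1,2,3\}\times\{1,2,3\},\qquad \tau=\big((v_\tau,w_\tau),\,c^+(\tau),\,c^-(\tau)\big)\,.$$
To {\em place a block $D$ at level $n$} means to take, for every member of $D$, one letter of level $n$ whose type has this member as its $S$-coordinate. These letters contribute $\alpha^nv(D)$ to $\|\cdot\|_+$ and $\beta^{-n}w(D)$ to $\|\cdot\|_-$, whatever their colours are.

\subsection{Proof of Proposition \ref{existence}}

The words are constructed separately for each type $\tau$, and we again write $M,v,w$ for $M_\tau,v_\tau,w_\tau$. We choose three parameters $t$, $K$ and $M_*$, in this order. They are the same for all of the finitely many types.

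\smallskip
\noindent
{\em Step 1: The small blocks.}
Put $a=v+2\alpha^t$ and $b=w+2\beta^t$. As $t\to\infty$, the vectors of $(\alpha\pm1)a$, divided by $2(\alpha\pm1)\alpha^t$, converge to $\vec e$ by (\ref{perron}). The same applies to $(\beta\pm1)b$ and $\vec e\,'$. By Lemma \ref{blocks} (2) we can therefore fix $t$ and blocks $L^\pm$ and $H^\pm$ with
$$v(L^\pm)=(\alpha\pm1)a\qquad\text{and}\qquad w(H^\pm)=(\beta\pm1)b\,.$$

\smallskip
\noindent
{\em Step 2: The sticks.}
The rings $\Lambda/2\Lambda$ and $\Lambda'/2\Lambda'$ are finite. Hence there are arbitrarily large $K\geq2$ for which $\alpha^K$ and $\beta^K$ are idempotent in these rings. For such $K$ we have
$$\tfrac12\,\alpha^K(v+\alpha^Ka)=\tfrac12(\alpha^K+\alpha^{2K})\,v+\alpha^{2K+t}\in\Lambda\,.$$
The vector of this element, divided by $\alpha^{2K}(v/2+\alpha^t)$, tends to $\vec e$ as $K\to\infty$. The analogous statements hold for $\beta$. So for $K$ large there are blocks $D_P$ and $D_Q$ with
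$$2v(D_P)=\alpha^K(v+\alpha^Ka)\qquad\text{and}\qquad2w(D_Q)=\beta^K(w+\beta^Kb)\,.$$
A further lower bound for $K$ will be imposed in Step 4. It depends only on the choices made in Step 1.

\smallskip
\noindent
{\em Step 3: The levels.}
Choose the integer $j$ such that
\begin{equation}
\label{balance}
1\leq\frac{\alpha^{M-j}v}{\beta^jw}\leq\alpha\beta\,,
\end{equation}
and put $u=M-j$. As $M_*\to\infty$, the quotient $j/M$ tends to $\log\alpha/\log\alpha\beta\in(0,1)$. So we may assume that $j$ and $u$ are greater than $K+2$.

The word $P$ consists of $D_P$ placed at level $j-K$, and $Q$ consists of $D_Q$ placed at level $j+K$. The words $A$ and $B$ together consist of one block $D_n$ placed at each level $n$ with $K\leq n\leq M-K$. These blocks are
$$D_K=L^+,\qquad D_n=L^-\ \ (K<n<j),\qquad D_n=H^-\ \ (j<n<M-K),\qquad D_{M-K}=H^+,$$
and one large block $D_j$, which is still to be determined. All these levels lie between $1$ and $M_*-1$, as Definition-Remark \ref{ladder} requires.

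With $p$ and $q$ as in (L6), Step 2 gives
\begin{equation}
\label{sticks}
2\alpha^up=v+\alpha^Ka\qquad\text{and}\qquad2\beta^{-u}q=\beta^{-M}(w+\beta^Kb)\,.
\end{equation}
Equivalently, $2p=\alpha^{-u}(v+\alpha^Ka)$ and $2q=\beta^{-j}(w+\beta^Kb)$. In particular $2p<v$ and $2q<w$ for large $M_*$. Furthermore, the following two sums telescope:
\begin{equation}
\label{telescope}
\sum_{n=K}^{j-1}\alpha^nv(D_n)=\alpha^Ka+\alpha^ja\,,\qquad
\sum_{n=j+1}^{M-K}\beta^{-n}w(D_n)=\beta^{K-M}b+\beta^{-j}b\,.
\end{equation}

We substitute (\ref{sticks}) and (\ref{telescope}) into (\ref{E+}) and (\ref{E-}). In (\ref{E+}) the terms $v$ and $\alpha^Ka$ cancel against $2\alpha^up$. In (\ref{E-}) the terms $\beta^{-M}w$ and $\beta^{K-M}b$ cancel against $2\beta^{-u}q$. After division by $\alpha^j$ and by $\beta^{-j}$, the two equations become $v(D_j)=\xi$ and $w(D_j)=\zeta$, where
\begin{align*}
\xi&=\alpha^{M-j}v-\sum_{n=j+1}^{M-K}\alpha^{n-j}v(D_n)-\kappa\,,&
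\kappa&=a+(v+\alpha^Ka)+2\alpha^Kv(D_Q)\,,\\
\zeta&=\beta^{j}w-\sum_{n=K}^{j-1}\beta^{j-n}w(D_n)-\kappa'\,,&
\kappa'&=b+(w+\beta^Kb)+2\beta^Kw(D_P)\,.
\end{align*}
No negative power of $\alpha$ or $\beta$ is left. Hence $\xi\in\Lambda$ and $\zeta\in\Lambda'$.

\smallskip
\noindent
{\em Step 4: The large block.}
The elements $\kappa$ and $\kappa'$ do not depend on $M$. The blocks which occur in the two sums are among $L^\pm$ and $H^\pm$, and so they depend neither on $K$ nor on $M$. By (\ref{perron}) there is thus a constant $C_1$, independent of $K$ and $M$, with
$$\big\|\alpha^{j-M}\vec\xi-v\,\vec e\,\big\|\leq C_1\alpha^{-K}+o(1)\qquad\text{and}\qquad
\big\|\beta^{-j}\vec\zeta-w\,\vec e\,'\big\|\leq C_1\beta^{-K}+o(1)\,.$$
Here $o(1)$ refers to $M_*\to\infty$ with $K$ fixed. Put $\rho=\beta^jw$. By (\ref{balance}), the distance from $\rho^{-1}(\vec\xi,\vec\zeta)$ to $J$ is at most
$$C_1\Big(\frac{\alpha\beta}{v}\,\alpha^{-K}+\frac1w\,\beta^{-K}\Big)+o(1)\,.$$
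In Step 2 we take $K$ so large that the first term is less than $\epsilon/2$. Then for large $M_*$ Lemma \ref{blocks} (1) provides the block $D_j$. This establishes (L6).

Since $\rho/2\leq w(D_j)\leq2\rho$, the number of members of $D_j$ is comparable to $\beta^j$. All other blocks have a size that is bounded independently of $M_*$.

\smallskip
\noindent
{\em Step 5: Order and colours.}
Two members of $D_u$ which are equal to $(v,w)$ are used for the syllable $x_{u,\tau}^2$. The word $A$ consists of this syllable and of all remaining letters placed from the blocks $D_n$ with $n\neq j$. The word $B$ consists of all remaining letters placed from $D_j$. These letters, and those of $P$ and $Q$, are taken with exponent $1$. This gives (L5) and the bounds for the word lengths.

We now prescribe both colours of the following syllables:
\begin{itemize}
\item the square, which has type $\tau$;
\item one letter of every type at each of the levels $K+1$ and $K+2$ in $A$, which is possible because a block contains every element of $S$ nine times;
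\item the first and the last letter of each of $P,A,Q,B$, chosen among the other letters and coloured so that (L2) and (L3) hold.
\end{itemize}
The number of prescribed syllables is bounded. The words $P$ and $Q$ have at least nine letters, and the lengths of $A$ and $B$ tend to infinity with $M_*$. So we can order each word in such a way that no two prescribed syllables are adjacent. Each remaining letter has at most two neighbours, and three colours are available. Thus in each of the two colourings the remaining letters can be coloured one after the other so that (L1) holds. Condition (L4) holds with $n_0=K+1$. \qed

\section{Periodic conjugacy classes}
\label{periodic}

\begin{prop}
\label{atoroidal}
If $M_*$ is sufficiently large, then the signs in the words $B_\tau$ of Proposition \ref{existence} can be chosen so that the shift $\phi$ is atoroidal.
\end{prop}

\begin{proof}
Choose all signs independently and uniformly at random. Consider two different positions in the sequences of exponents of the words $B_\tau$ and $B_\tau^{-1}$, for $\tau\in\T$. The event that the subsequences of length $M_*^2$ at these positions agree is given by $M_*^2$ equations, each of the form $e_i=\pm e_{i'}$ between two of the signs.

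If the two subsequences come from different words $B_\tau$, or from the same word read in the same direction, these equations are independent. If they come from $B_\tau$ and $B_\tau^{-1}$, then either the equations are inconsistent, or at least half of them are independent. In all cases the event has probability at most $2^{-M_*^2/2}$. There are at most $(2\,|\T|\,C^{M_*})^2$ pairs of positions. So for large $M_*$ we can fix the signs in such a way that no subsequence of length $M_*^2$ occurs twice.

Now consider the presentation of $G$ from Definition-Remark \ref{ladder}. Its relators are the shifts of
$$x_{M_\tau,\tau}^{-1}\,P_\tau\,A_\tau\,Q_\tau^{-1}\,x_{0,\tau}\,Q_\tau\,B_\tau\,P_\tau^{-1}\,,$$
and they are cyclically reduced by (L1)--(L3). Each relator consists of a shift of $B_\tau$, which we call its {\em main part}, and of one further interval of length $O(M_*)$.

Take a piece, together with two different occurrences of it. Delete from the piece every letter which in one of the two occurrences lies outside the main part. This removes $O(M_*)$ letters in at most four intervals, and so it leaves at most five intervals. Suppose that one of the latter has length at least $M_*^2$. By the choice of the signs, its two occurrences then have the same type $\tau$, the same direction and the same position in $B_\tau$. They also belong to the same shift, since the levels of the letters agree. Hence the two occurrences of the piece coincide, which is a contradiction.

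Thus all pieces have length $O(M_*^2)$, while all relators have length at least $\theta^{M_*}$. For large $M_*$ the presentation therefore satisfies $C'(1/6)$.

Assume that $\phi^k$ fixes a non-trivial conjugacy class, for some $k\geq1$. Let $U$ be a shortest word in the letters $x_{n,\tau}$, $n\in\Z$, which represents an element of this class. Then $U$ is cyclically reduced, and no cyclic permutation of $U$ contains more than half of a relator. Let $U'$ be obtained from $U$ by adding a large multiple of $k$ to all levels. It has the same properties, and it represents an element of the same class. We take the multiple so large that every level in $U'$ exceeds every level in $U$ by more than $2(M_*+1)$. But the levels within one relator differ by at most $M_*+1$. This contradicts Proposition \ref{annular}.
\end{proof}

\section{Applications and discussions}
\label{applications}

\subsection{The two realization results}

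\begin{proof}[Proof of Theorem \ref{main}]
Let $\T$ be as in Proposition \ref{existence}. Every sufficiently large $N$ is a sum $\sum_{\tau\in\T}M_\tau$ with $M_\tau\in\{M_*,M_*+1\}$, where $M_*=\lfloor N/|\T|\rfloor$. Take the ladder from Proposition \ref{existence}, with the signs from Proposition \ref{atoroidal}. It is still balanced, by Remark \ref{signs}.

Its shift $\phi$ is an atoroidal automorphism of a free group of rank $N$. By Proposition \ref{two-sided} we have $\lambda(\phi)=\alpha$ and $\lambda(\phi^{-1})=\beta$. The same proposition provides a train track representative to which Proposition \ref{criterion} applies. Hence $\phi$ is fully irreducible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weak}]
The condition is necessary by Fact \ref{growth}, and the identity realizes $(1,1)$. Let $\alpha,\beta>1$ be weak Perron numbers. Every weak Perron number has a power which is a Perron number (see \cite{Th}), and powers of Perron numbers are Perron numbers. So there is $k\geq1$ such that $\alpha^k$ and $\beta^k$ are both Perron numbers.

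Let $\psi$ be the automorphism of $F=\FN$ constructed above for $(\alpha^k,\beta^k)$. Let $f:\Gamma\to\Gamma$ and $f':\Gamma'\to\Gamma'$ be the base point preserving train track maps for $\psi$ and $\psi^{-1}$. On the free product of $k$ copies of $F$ we define $\phi$ as follows. It maps the $i$-th copy identically to the next one for $i<k$, and it maps the last copy to the first one by $\psi$.

The same rule, with $f$ in place of $\psi$, defines a train track map on the wedge of $k$ copies of $\Gamma$. Its transition matrix is irreducible. The $k$-th power of this matrix consists of $k$ diagonal blocks $M(f)$, so that its Perron--Frobenius eigenvalue is $\alpha$. Running through the copies in the opposite order and using $f'$, we obtain such a map for $\phi^{-1}$ with eigenvalue $\beta$.
\end{proof}

\subsection{Invariant measures}

We return to the towers (\ref{tower}). The group $\Out(\FN)$ acts on currents on the left and on trees on the right, and the intersection form of \cite{KL} satisfies $\langle T\phi,\mu\rangle=\langle T,\phi\mu\rangle$. A current $\mu$ is {\em dual} to a tree $T$ if $\langle T,\mu\rangle=0$.

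\begin{cor}
\label{currents}
Let $\alpha,\beta>1$ be Perron numbers, and let $N$ be sufficiently large. Then there is an atoroidal fully irreducible $\phi\in\Out(\FN)$ with the following properties.
\begin{enumerate}
\item The stationary towers of $\phi$ and $\phi^{-1}$ have uniquely ergodic laminations. Their currents $\mu_+$ and $\mu_-$ satisfy $\phi\mu_+=\alpha\mu_+$ and $\phi^{-1}\mu_-=\beta\mu_-$.
\item The attracting tree $T$ of $\phi$ satisfies $T\phi=\alpha T$, and it is dual to the current $\mu_-$, which satisfies $\phi\mu_-=\beta^{-1}\mu_-$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\phi$ from the proof of Theorem \ref{main}. Both transition matrices are primitive, so both laminations are uniquely ergodic by \cite{BHL}. The attracting current and the attracting tree of a fully irreducible automorphism are multiplied by its stretch factor, see \cite{Ma} and \cite{LL}. Finally,
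$$\alpha\langle T,\mu_-\rangle=\langle T\phi,\mu_-\rangle=\langle T,\phi\mu_-\rangle=\beta^{-1}\langle T,\mu_-\rangle\,,$$
which forces $\langle T,\mu_-\rangle=0$.
\end{proof}

\subsection{A question on the rank}

We have made no attempt to keep the rank small. The set of types is already large when $\alpha$ or $\beta$ has a conjugate of nearly the same modulus. Moreover, Step 3 of \S\ref{equations} needs a number of levels which grows with the ratio of $\log\alpha$ and $\log\beta$. Some growth with this ratio is unavoidable, by \cite{HM1}. The simplest case which remains open to us is the following.

\begin{question}
Let $N(m,n)$ be the least rank in which two integers $m,n\geq2$ are the stretch factors of a fully irreducible automorphism and of its inverse. How does $N(m,n)$ grow? In particular, is $N(m,m)$ bounded?
\end{question}

\section{Appendix: Lattice points in convex cones}
\label{cones}

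We keep the notation of \S\ref{equations}, and we identify $\Omega=\Lambda\times\Lambda'$ with a lattice in $V\times V'$.

\begin{proof}[Proof of Lemma \ref{blocks}]
Let $\mathcal O\subseteq V\times V'$ be the open cone on which both $\pi$ and $\pi'$ are positive. It contains $J$. Every point of $\mathcal O$ lies in the interior of a cone spanned by finitely many points of $\Omega\cap\mathcal O$. Since $J$ is compact, there is a finite set $S\subseteq\Omega\cap\mathcal O$ which spans a cone $\mathcal C$ with $J$ in its interior.

We add to $S$ the pair $(1,1)$ and, for every element $z$ of a basis of $\Omega$, a point $z+m(1,1)$ which lies in $\mathcal O$. Then $S$ generates the group $\Omega$. Choose $\epsilon>0$ so small that the closed $2\epsilon$-neighbourhood of $J$ is contained in $\mathcal C$, and that $\pi'$ takes values in $[1/2,2]$ on it.

\smallskip
\noindent
(1) Only finitely many points of $\Omega$ have the form $\sum_{s\in S}r_s\,s$ with $0\leq r_s<1$. Each of them is an integer combination of $S$. Choose an integer $m_0\geq0$ such that all coefficients in these combinations are at least $-m_0$, and put $z_0=(m_0+9)\sum_{s\in S}s$.

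Let $z\in\Omega$ with $z-z_0\in\mathcal C$. Write $z-z_0$ as a non-negative real combination of $S$, and split each coefficient into its integral and its fractional part. The fractional parts give one of the finitely many points above. Hence $z$ is an integer combination of $S$ with all coefficients at least $9$, that is, the sum of a block.

Now put $\rho_0=\|z_0\|/\epsilon$. If $\rho\geq\rho_0$ and $\rho^{-1}z$ is within $\epsilon$ of $J$, then $\rho^{-1}(z-z_0)$ is within $2\epsilon$ of $J$. Thus $z-z_0\in\mathcal C$, and $z$ is the sum of a block. The bounds for $\zeta$ follow by applying $\pi'$ to $\rho^{-1}z$.

\smallskip
\noindent
(2) Choose $i_m$ with $\beta^{i_m}\leq\rho_m<\beta^{i_m+1}$. By (\ref{perron}) for $\beta$, the lattice point $(\xi_m,\beta^{i_m})$, divided by the real number $\beta^{i_m}$, approaches $J$. So (1) applies to it for large $m$.

For a sequence $\zeta_m\in\Lambda'$ with $\rho_m^{-1}\vec\zeta_m\to\vec e\,'$, choose $i_m$ with $\alpha^{i_m}\leq\rho_m<\alpha^{i_m+1}$. Then the lattice point $(\alpha^{i_m},\zeta_m)$, divided by $\rho_m$, approaches $J$, and (1) applies again.
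\end{proof}

\end{document}
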